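\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\Tr}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ee}{\mathbf e}
\newcommand{\TT}{\mathsf T}
\newcommand{\vin}{v^{\mathrm{in}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Solutions to the Euler equations in $C^0_tH^s$ for all initial data in $H^s$, $0\le s<1/2$}
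\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every divergence-free field in $H^s(\T^d)$, where $0\le s<1/2$ and $d\ge2$, is the initial datum of infinitely many global weak solutions to the incompressible Euler equations in $C^0_tH^s$. At positive times the solutions lie in $W^{\sigma,q}$ whenever $\sigma q<1$, and their energy can be prescribed from any positive time onwards. Khor and Miao had obtained solutions in $C^0_tH^\beta$ for $\beta<\min(s/216,1/66)$. In three dimensions, we also show that existence in our class fails for $1/2<s<3/2$, and that the energy must in general be allowed to exceed its initial value.
\end{abstract}

\section{Introduction}

We consider the initial value problem for the incompressible Euler equations
\begin{equation}\label{e:euler}
\del_tv+\div(v\otimes v)+\nabla P=0,\qquad \div v=0,\qquad v|_{t=0}=\vin
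\end{equation}
on $\T^d=(\R/\Z)^d$, $d\ge2$. A \emph{weak solution} is a divergence-free field $v$, weakly continuous in time with values in $L^2$, that satisfies \eqref{e:euler} against divergence-free test fields. It is \emph{admissible} if $\|v(t)\|_{L^2}\le\|\vin\|_{L^2}$ for all $t$. By a Galilean transformation, we may and do assume that $\vin$ has mean zero.

Using the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS09}, Wiedemann \cite{Wie11} found global weak solutions for all $L^2$ data, with a jump in the energy at $t=0$. Demmel and Wiedemann \cite{DW26} have recently obtained admissible ones. Neither result provides strong continuity at all times, or any smoothness. Cheskidov, Zeng and Zhang \cite{CZZ26} construct admissible solutions in $C^0_tL^2$ for a special class of data. For arbitrary data in $H^s(\T^3)$, $s>0$, Khor and Miao \cite{KM22} constructed solutions in $C^0_tH^\beta$ with $\beta<\min(\frac s{216},\frac1{66})$. Together with Ye \cite{KMY22}, they treated H\"older data below the exponent $1/3$ of Isett's theorem \cite{Ise18}, with an arbitrarily small loss of regularity.

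More is known if the datum is not prescribed. Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV21} reached $C^0_tH^\beta(\T^3)$ for every $\beta<1/2$. Novack and Vicol \cite{NV23} added almost optimal integrability; see also \cite{GKN23}, and \cite{GR24,LZ26} for planar constructions. The schemes of \cite{BMNV21,NV23} approximate a given datum in $L^2$ but do not attain it.

We reach the exponent $1/2$ for every datum, and lose no regularity. Let
\[
\W=\bigcap\big\{W^{\sigma,q}:\ 1\le q<\infty,\ 0<\sigma<1/q\big\}.
\]
This Fr\'echet space embeds in $H^\beta$ for all $\beta<1/2$, and in $L^q$ for all $q<\infty$.

\begin{thm}\label{t:main}
Let $d\ge2$ and $0\le s<1/2$, and let $\vin\in H^s(\T^d)$ be divergence-free with mean zero. Let $T>0$, and let $e:[T,\infty)\to[0,\infty)$ be locally Lipschitz. Then \eqref{e:euler} has infinitely many weak solutions
\[
v\in C^0([0,\infty);H^s)\cap C^0((0,\infty);\W)
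\]
such that $\int_{\T^d}|v(x,t)|^2\dd x=e(t)$ for all $t\ge T$.
\end{thm}

The second theorem shows that neither the range of $s$ nor the control of the energy can be improved by much.

\begin{thm}\label{t:neg}
Let $d=3$ and $0<s<3/2$. There is a divergence-free $\vin\in H^s(\T^3)$ with mean zero such that, for every $T>0$:
\begin{enumerate}
\item[(a)] no admissible weak solution of \eqref{e:euler} belongs to $L^\infty(0,T;H^s)$;
\item[(b)] if $s>1/2$, no weak solution belongs to $C^0([0,T];H^s)\cap C^0((0,T];\W)$;
\item[(c)] if $s\ge5/6$, no weak solution belongs to $L^\infty(0,T;H^s)$.
\end{enumerate}
\end{thm}

Thus the range in Theorem \ref{t:main} is optimal in three dimensions, except possibly for the endpoint. If one asks only for a solution in $C^0_tH^s$, with no additional integrability, then the range $1/2\le s<5/6$ is left open. We know of no construction of non-conservative solutions in $C^0_tH^s$ for such $s$.

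Theorem \ref{t:neg} is much the easier result. It combines weak--strong stability with shear flows of the kind studied by Bardos and Titi \cite{BT10}. Stronger forms of norm inflation and loss of regularity for classical solutions are proved in \cite{Luo24,JMO25}.

\section{Outline of the convex integration scheme}

\subsection{Notation and the main propositions}

Throughout, $(\sigma,q)$ is any pair with $1\le q<\infty$ and $0<\sigma<1/q$. Constants in $\lesssim$ may depend on $d,s,\sigma,q$; further dependence is shown by a subscript. We write $\PP$ for the Leray projection, $|Df|$ for the total variation of $f$ in space, and
\[
[f]_{\sigma,q}^q=\int_{\R^d}\|f(\cdot+h)-f\|_{L^q}^q\,|h|^{-d-\sigma q}\dd h .
\]
Since $\|f(\cdot+h)-f\|_{L^1}\le\min(2\|f\|_{L^1},|h||Df|)$, we have
\begin{equation}\label{e:interp}
[f]_{\sigma,q}^q\lesssim\|f\|_{L^\infty}^{q-1}\|f\|_{L^1}^{1-\sigma q}|Df|^{\sigma q}.
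\end{equation}
If the functions $f_i$ are supported on disjoint sets, then
\begin{equation}\label{e:disjoint}
\Big[\sum f_i\Big]_{\sigma,q}^q\le2^{q-1}\sum[f_i]_{\sigma,q}^q .
\end{equation}

A \emph{subsolution} on a time interval $I$ is a pair $(v,R)$ of class $C^5$ on $\T^d\times I$, with $R$ symmetric, such that for some pressure $P$,
\begin{equation}\label{e:ER}
\del_tv+\div(v\otimes v)+\nabla P=\div R,\qquad\div v=0 .
\end{equation}
The \emph{diamond} with smooth axis $z(t)$, radius $r\le1/4$, centre time $t_*$ and half-height $\tau$ is the set
\[
O=\{(x,t):|x-z(t)|_\infty<r(1-|t-t_*|/\tau)\}.
\]
We require $[t_*-2\tau,t_*+2\tau]\subset I$, and call $a=r/\tau$ the \emph{amplitude} of $O$. The rescaled subsolution is defined for $(y,\varsigma)\in[-2,2]^{d+1}$ by
\[
\hat v(y,\varsigma)=\frac{v(z(t)+ry,t)-\dot z(t)}a,\qquad \hat R(y,\varsigma)=\frac{R(z(t)+ry,t)}{a^2},\qquad t=t_*+\tau\varsigma .
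\]

\begin{prop}[From subsolutions to solutions]\label{p:real}
Let $(v,R)$ be a subsolution on $I$, and let $\{O_i\}$ be a locally finite family of diamonds covering $\{R\ne0\}$. Suppose that for some $K\ge1$ and all $i$:
\begin{enumerate}
\item[(i)] the rescaled pair $(\hat v,\hat R)$ of $O_i$ has $C^5$ norm at most $K$;
\item[(ii)] $O_i$ meets at most $K$ diamonds $O_j$. For these, $a_j\le Ka_i$, and $|\dot z_i-\dot z_j|\le Ka_i$ at all times when both diamonds have non-empty slices.
\end{enumerate}
Then there is $w\in C^0(I;\W)$ such that $v+w$ is a weak solution. Outside $\bigcup O_i$, we have $w=0$ and the pressure is unchanged. Moreover,
\begin{equation}\label{e:real}
\|w(t)\|_{L^q}^q\lesssim_K\sum a_i^qr_i^d,\qquad \|w(t)\|_{W^{\sigma,q}}^q\lesssim_K\sum a_i^qr_i^{d-\sigma q},
\end{equation}
where the sums run over the diamonds with non-empty slice at time $t$.
\end{prop}

Any finite family satisfies (i) and (ii) for some $K$, which gives the following.

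\begin{cor}\label{c:real}
If $R$ has compact support in an open set $\mathcal U\subset\T^d\times\operatorname{int}I$, then there is a weak solution in $C^0(I;\W)$ whose velocity and pressure equal $v$ and $P$ outside a compact subset of $\mathcal U$.
\end{cor}

The other two main propositions are consequences of Proposition \ref{p:real}.

\begin{prop}[Attaining the datum]\label{p:data}
Let $s$ and $\vin$ be as in Theorem \ref{t:main}, and let $T>0$. There is a weak solution $v\in C^0([0,T];H^s)\cap C^0((0,T];\W)$ with $v(0)=\vin$ and $v(T)=0$.
\end{prop}

\begin{prop}[Prescribing the energy]\label{p:energy}
For every locally Lipschitz $e:\R\to[0,\infty)$ there is a weak solution $v\in C^0(\R;\W)$ with $\|v(t)\|_{L^2}^2=e(t)$ for all $t$.
\end{prop}

By time reversal, Proposition \ref{p:data} also joins any two such data exactly, in any given time. In \cite{BMNV21,NV23} the end states are reached up to an error in $L^2$.

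\subsection{Proof of Theorem \ref{t:main} using Propositions \ref{p:data} and \ref{p:energy}}

Extend $e$ to a non-negative locally Lipschitz function on $\R$ that vanishes for $t\le T/2$. Use Proposition \ref{p:data} on $[0,T/2]$ and Proposition \ref{p:energy} on $[T/2,\infty)$. Both solutions vanish at $T/2$, so together they form a weak solution with the required properties. Different extensions of $e$ give different solutions. \hfill\qedsymbol

\subsection{Sketch of the proofs and organisation of the paper}

A constant stress on a polytope is cancelled \emph{exactly}, up to a pressure, by one piecewise constant shear flow of frequency $\lambda$. We cut this flow off with quadratic splines. The remaining stress is then piecewise constant again, and it is confined to a boundary layer of relative volume $O(1/\lambda)$. Repeating the step with $\lambda=1,2,3,\dots$ gives increments that decay factorially in $L^1$ and grow at most exponentially in $L^\infty\cap BV$. By \eqref{e:interp}, they are summable in $\W$.

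At times $t\sim1/G$, our subsolution is modelled on a truncation of $\vin$ with Lipschitz constant about $G$. The truncation has a length scale $\ell(x)$ that depends on the position. Passing from one level $G$ to the next creates a stress of size $(G\ell)^2$. By \eqref{e:real}, the cost in the squared $H^s$ norm is
\[
G^2\int\ell^{2-2s}\dd x=G^{2s}\|G\ell\|_{L^p}^p,\qquad p=2-2s .
\]
This tends to zero as $G\to\infty$. Since $p>1$ when $s<1/2$, it can be followed through the evolution by $L^p$ estimates.

Section \ref{s:prep} develops the Euler flow at a variable length scale. Propositions \ref{p:real}, \ref{p:data} and \ref{p:energy} are proved in Sections \ref{s:incr}, \ref{s:data} and \ref{s:energy}, and Theorem \ref{t:neg} in Section \ref{s:neg}. Auxiliary lemmas are in the appendices.

\subsection{Comparison with earlier work}

In \cite{KM22}, each stage has a single length scale. The missing frequencies of the datum enter through a stationary corrector that has to be as small as the next stress, and this causes the factor $216$. We instead remove frequencies forward in time, each at its local turnover time. Unlike \cite{KM22,BMNV21,NV23}, we use no Mikado flows, so no gluing or pipe dodging is needed to keep them apart.

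Several ingredients are known. The linear relaxation and the use of potentials to localise waves come from \cite{DS09}. R\"uland, Zillinger and Zwicknagl \cite{RZZ16} obtained fractional regularity for piecewise affine constructions in elasticity by interpolating between $L^1$ and $BV$. Our truncation is a Calder\'on--Zygmund decomposition, of the kind used in \cite{KK13} to find near-minimisers in real interpolation. The Lagrangian div--curl system follows Frisch and Zheligovsky \cite{FZ14}. The time-dependent frequency cutoff used when $s=0$ is in the spirit of \cite{CZZ24,CZZ26}.

\section{Initial preparations: scale functions and classical flows}\label{s:prep}

In this section $0<s<1/2$, $p=2-2s$ and $p_0=(1+p)/2\in(1,p)$. Functions on $\T^d$ are regarded as periodic functions on $\R^d$.

\subsection{Scale functions}

For a positive function $\rho$ on $\T^d$, put
\[
\osc(f;x,r)=\inf_c\Big(\fint_{B(x,r)}|f-c|^{p_0}\Big)^{1/p_0},\qquad
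\langle f\rangle_\rho=\sup_x\sup_{r\ge\rho(x)}\frac{\osc(f;x,r)}{\sqrt{r\rho(x)}} .
\]
Let $\rho_*(x)=\inf_y(\rho(y)+|x-y|)$ be the largest $1$-Lipschitz minorant of $\rho$. A \emph{scale function} is a $1$-Lipschitz function $\ell:\T^d\to(0,1]$. For such $\ell$, define
\[
\|f\|_\ell=\langle f\rangle_\ell+\sup_x\big\|(\nabla f)(x+\ell(x)\,\cdot\,)\big\|_{C^{5,1/2}(B(0,1/2))} .
\]
In particular $\|\nabla f\|_{L^\infty}\le\|f\|_\ell$. Let $\X_\ell$ be the Banach space of mean-zero vector fields in $C^{6,1/2}(\T^d)$ with this norm. All constants below are independent of $\ell$.

\begin{lem}\label{l:scale}
\begin{enumerate}
\item[(a)] $\langle f\rangle_\rho$ is non-increasing in $\rho$. Also $\langle f\rangle_{K^2\rho}\le K^{-1}\langle f\rangle_\rho$ for $K\ge1$, and $\langle f\rangle_{\min(\rho,\rho')}\le\max(\langle f\rangle_\rho,\langle f\rangle_{\rho'})$.
\item[(b)] If $\inf\rho>0$, then $\langle f\rangle_{\rho_*}\le C_1\langle f\rangle_\rho$ with $C_1=C_1(d)$. The same holds with $2$ in place of $p_0$.
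\item[(c)] If $\ell\le\ell'\le K\ell$ are scale functions, then $\|f\|_{\ell'}\lesssim_K\|f\|_\ell$.
\item[(d)] If $X=\mathrm{id}+Y$ preserves volume and $\|Y\|_\ell\le1/4$, then $\tilde\ell=\frac12\ell\circ X^{-1}$ is a scale function, and $\|f\circ X^{-1}\|_{\tilde\ell}\lesssim\|f\|_\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the definition, which imposes a separate condition at each $x$. For (b), choose $y$ with $\rho(y)+|x-y|\le2\rho_*(x)$. If $r\ge\rho_*(x)$, then $B(x,r)\subset B(y,3r)$ and $3r\ge\rho(y)$, which gives the claim.

In (c), the oscillation term is covered by (a). For the H\"older term, note that $\ell\sim_K\ell'(x)$ on $B(x,\ell'(x)/2)$. In (d), $X^{-1}$ is $\frac43$-Lipschitz. The oscillation term is controlled because $X^{-1}B(X(x),r)\subset B(x,2r)$, and the H\"older term by the chain rule.
\end{proof}

\subsection{Truncation}\label{ss:trunc}

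Let $\kappa=1/(100d)$. By Vitali's lemma there are finitely many points $x_i$ such that, with $\ell_i=\ell(x_i)$, the balls $B(x_i,\kappa\ell_i)$ cover $\T^d$ and the balls $B(x_i,\kappa\ell_i/5)$ are disjoint. Each ball $B(x_i,\ell_i/2)$ meets boundedly many others, and these have comparable radii. Hence
\begin{equation}\label{e:whitney}
\sum_i\ell_i^{d+\nu}\sim_\nu\int_{\T^d}\ell^\nu\dd x\qquad(\nu\ge0).
\end{equation}
Take a partition of unity $\chi_i\ge0$ with $\supp\chi_i\subset B_i=B(x_i,2\kappa\ell_i)$, with $\chi_i\gtrsim1$ on $B(x_i,\kappa\ell_i)$, and with $|\nabla^n\chi_i|\lesssim_n\ell_i^{-n}$.

Let $\|Y\|_\ell<c_0$, where $c_0\le1/4$ is a small constant, and put $X=\mathrm{id}+Y$. For a vector field $f$, let $\pi_i$ be the function of the form $\alpha_i+\beta_i(X-X(x_i))$, with a constant vector $\alpha_i$ and a constant matrix $\beta_i$, such that
\begin{equation}\label{e:moments}
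\int\chi_i(f-\pi_i)\dd x=0,\qquad\int\chi_i(f-\pi_i)\otimes X\dd x=0 .
\end{equation}
Set $\Tr_Yf=\sum_i\chi_i\pi_i$. This has the same mean as $f$.

\begin{lem}\label{l:trunc}
For small $c_0$, the map $Y\mapsto\Tr_Yf$ is well defined and holomorphic on the complex ball $\|Y\|_\ell<c_0$. It satisfies $\|\Tr_Yf\|_\ell\lesssim\langle f\rangle_\ell$, $\|\Tr_Yf\|_{L^p}\lesssim\|f\|_{L^p}$, and
\begin{equation}\label{e:trunc}
\|f-\Tr_Yf\|_{L^p}\lesssim\|\ell\|_{L^p}\,\sup_i\ell_i^{-1}\inf_c\Big(\fint_{B_i}|f-c|^2\Big)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Consider the Gram matrix of $1$ and the components of $(X-X(x_i))/\ell_i$, for the probability measure proportional to $\chi_i\dd x$. It is uniformly positive definite when $Y=0$, and it changes by $O(\|\nabla Y\|_{L^\infty})$. So $\alpha_i$ and $\beta_i$ are holomorphic in $Y$, and for every constant $c$,
\[
|\alpha_i-c|+\ell_i|\beta_i|\lesssim\fint_{B_i}|f-c| .
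\]
Bounded overlap and \eqref{e:whitney} give the two $L^p$ estimates. If $r\ge\ell(x)$, every $B_i$ that meets $B(x,r)$ lies in $B(x,2r)$. Therefore $\osc(\Tr_Yf;x,r)\lesssim\osc(f;x,2r)$. Every $B_i$ that meets $B(x,\ell(x)/2)$ lies in $B(x,\ell(x))$ and has $\ell_i\sim\ell(x)$. So the H\"older term at $x$ is $\lesssim\osc(f;x,\ell(x))/\ell(x)$.
\end{proof}

\subsection{Classical flows}

\begin{lem}\label{l:minor}
Let $1\le m\le d$, and let $J=\det(\del_{i_\alpha}f_\beta)_{\alpha,\beta\le m}$ be a Jacobian minor of periodic scalar functions. Then $\|\nabla\Delta^{-1}J\|_\ell\lesssim\prod_\beta\|f_\beta\|_\ell$. In particular, $\PP$ is bounded on $\X_\ell$.
\end{lem}
\begin{proof}
Assume that $\|f_\beta\|_\ell\le1$ for all $\beta$, and put $b=\nabla\Delta^{-1}J$. By Piola's identity, $J=\div((f_1-c)H)$ for every constant $c$, where $|H|\lesssim1$. So $b$ is a Calder\'on--Zygmund operator applied to $(f_1-c)H$. Use $L^{p_0}$ boundedness on $B(x,2r)$, and the bound on the gradient of the kernel outside it. This gives
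\[
\osc(b;x,r)\lesssim\sum_{i\ge1}2^{-i}\Big(\fint_{B(x,2^ir)}|f_1-c|^{p_0}\Big)^{1/p_0}.
\]
Let $r\ge\ell(x)$, and let $c$ be the optimal constant on $B(x,r)$. By telescoping, the $i$th average is $\lesssim\sum_{j\le i}\osc(f_1;x,2^jr)\lesssim2^{i/2}\sqrt{r\ell(x)}$. Hence $\langle b\rangle_\ell\lesssim1$.

After rescaling by $\ell(x)$, the function $J$ is bounded in $C^{5,1/2}$ on $B(x,3\ell(x)/4)$. The interior Schauder estimate for $\Delta b=\nabla J$, together with $\osc(b;x,\ell(x))\lesssim\ell(x)$, bounds the H\"older term.
\end{proof}

\begin{prop}[Lagrangian equation]\label{p:lag}
For small $c_0$ there are holomorphic maps $\mathcal F$ and $\mathcal G$ on $\{\|Y\|_\ell<c_0\}$, with values in the bilinear and linear operators on $\X_\ell$ respectively. They are bounded uniformly in $\ell$, satisfy $\mathcal G(0)=\PP$, and have the following property. Let $v_0\in\X_\ell$ be divergence-free, let $g\in C^0_t\X_\ell$, and suppose that
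\begin{equation}\label{e:lag}
\ddot Y=\mathcal F(Y)[\dot Y,\dot Y]+\mathcal G(Y)g,\qquad Y(0)=0,\quad\dot Y(0)=v_0 .
\end{equation}
Then $X=\mathrm{id}+Y$ preserves volume, and $v=\dot X\circ X^{-1}$ solves the Euler equations with force $g\circ X^{-1}$.
\end{prop}
\begin{proof}
Write $\det(\Id+\nabla Y)=1+\div Y+\mathcal D(Y)$, so that $\mathcal D$ is a sum of minors of order at least two. Let $\PP_0$ be $\PP$ followed by subtraction of the mean. Consider the equation
\begin{equation}\label{e:b}
b=\PP g-\PP_0\big(\nabla Y^\TT(b-g)\big)-\nabla\Delta^{-1}\big(\mathcal D'(Y)[b]+\mathcal D''(Y)[\dot Y,\dot Y]\big)
\end{equation}
for $b\in\X_\ell$. We have $(\PP_0h)_j=\Delta^{-1}\del_i(\del_ih_j-\del_jh_i)$. For $h=\nabla Y^\TT(b-g)$, the bracket is a sum of $2\times2$ minors. So Lemma \ref{l:minor} applies to every term of \eqref{e:b}, and the terms linear in $b$ have operator norm $O(\|Y\|_\ell)$. A Neumann series gives the solution $b=\mathcal F(Y)[\dot Y,\dot Y]+\mathcal G(Y)g$.

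Now let $\ddot Y=b$. The divergence of \eqref{e:b} says that $\del_t^2\det\nabla X=0$. The initial conditions then give $\det\nabla X=1$. The curl of \eqref{e:b} says that $\nabla X^\TT(\ddot X-g)$ is curl-free. Hence $(\ddot X-g)\circ X^{-1}$ is curl-free. It has mean zero, so it is a periodic gradient.
\end{proof}

Taking $g=0$ and using Lemma \ref{l:scale}(d), we obtain local existence.

\begin{cor}\label{c:exact}
If $v_0\in\X_\ell$ is divergence-free and $\|v_0\|_\ell\le G$, then there is a $C^6$ solution with datum $v_0$ on $[0,c/G]$, where $c=c(d,s)>0$. It satisfies $\|v(t)\|_{\ell(t)}\lesssim G$ for scale functions $\ell(t)$ that are equimeasurable with $\ell/2$.
\end{cor}

\section{Definition of the velocity increment}\label{s:incr}

In this section we prove Proposition \ref{p:real}. We work in $\R^d\times\R$ with the linear system
\begin{equation}\label{e:lin}
\del_tv+\div U=0,\qquad\div v=0,\qquad U=U^\TT .
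\end{equation}
A state $(v,U)$ is \emph{Eulerian} if $U-v\otimes v\in\R\,\Id$. A \emph{correction} of $(v,U)$ in a bounded open set $\Omega$ is a solution $(w,Z)\in L^2\times L^1$ of \eqref{e:lin} on $\R^{d+1}$ with the following properties: it vanishes outside $\Omega$, we have $w\in C^0(\R;\W)$, and $(v+w,U+Z)$ is Eulerian almost everywhere in $\Omega$. If $(w,Z)$ solves \eqref{e:lin} and $z$ is a smooth path, then so does
\begin{equation}\label{e:gal}
(x,t)\mapsto\big(w,\ Z+\dot z(t)\otimes w+w\otimes\dot z(t)\big)\big|_{(x-z(t),t)} .
\end{equation}

We use two tools from the appendices. The first is a homogeneous second-order operator $\mathcal B$ with constant coefficients, whose range consists of solutions of \eqref{e:lin} (Lemma \ref{l:pot}). The second is a compactly supported function $M$ on $\R^{d+1}$ whose second derivatives are constant on each \emph{tile} of a periodic partition into convex polytopes (Lemma \ref{l:spline}). No facet of a tile lies in a time slice.

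\subsection{Laminates}

The \emph{speed} of a hyperplane $\{\xi\cdot x=b_0+b_1t\}$, $|\xi|=1$, is $|b_1|$. An \emph{$(r,a)$-cell} is a bounded open convex polytope $\Omega\subset\R^{d+1}$ together with a constant state $(v,U)$, such that the time slices of $\Omega$ have diameter at most $r$, its facets have speed at most $a$, and $|v|\le a$, $|U|\le a^2$.

\begin{lem}\label{l:lam}
There is $C=C(d)$ such that for every $(r,a)$-cell and every $\lambda\ge1$, there is a solution $(w,Z)$ of \eqref{e:lin} that vanishes outside $\Omega$ and satisfies
\[
|w|\le Ca,\qquad|Z|\le Ca^2,\qquad|Dw(t)|\le Ca\lambda r^{d-1},\qquad w\in C^0(\R;L^1).
\]
The state $(v+w,U+Z)$ is Eulerian almost everywhere in $\Omega$ outside finitely many disjoint polytopes, on which it defines $(Cr/\lambda,Ca)$-cells. At most $C\lambda^{d-1}$ of these meet any time slice.
\end{lem}
\begin{proof}
By scaling, assume that $r=a=1$. By \eqref{e:gal} with $z(t)=tv$, we may assume that $v=0$, $|U|\le2$, and the facets have speed at most $2$. After a rotation, $U=\mu\Id+S$, where $S\ge0$ is diagonal and $S\ee_1=0$.

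Let $f$ be a function on $\R$ with period $2(d-1)$ that is constant on each interval $(n,n+1)$, and takes each of the values $\pm\sqrt{(d-1)S_{ii}}\,\ee_i$, $2\le i\le d$, once per period. Both $f$ and $F=f\otimes f-S$ have mean zero. So their values on $(n,n+1)$ are the second differences of bounded periodic sequences $g(n)$ and $H(n)$, with $g\cdot\ee_1=0$, $H=H^\TT$ and $H\ee_1=0$. In the notation of Appendix \ref{a:pot}, put
\[
c(n)=\big(g(n)\otimes\ee_1-\ee_1\otimes g(n),\ H(n)\boxtimes(\ee_1\otimes\ee_1)\big).
\]
Write $y=(x,t)$, and let $k_1$ be the $x_1$-component of $k\in\Z^{d+1}$. By Lemma \ref{l:spline}(b) and the definition of $\mathcal B$,
\begin{equation}\label{e:full}
\mathcal B\sum_{k\in\Z^{d+1}}\lambda^{-2}c(k_1)M(\lambda y-k)=(f,F)(\lambda x_1).
\end{equation}
Define $(w,Z)$ by keeping only those terms of \eqref{e:full} whose support lies in $\Omega$.

This pair is bounded, and it is constant on each tile scaled by $1/\lambda$. At most $C\lambda^d$ of the retained terms meet a given time slice. By Lemma \ref{l:spline}(a), each of them has variation at most $C\lambda^{1-d}$ there, and is continuous in time with values in $L^1$. This proves the estimates.

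Call a scaled tile $Q$ \emph{good} if every function $M(\lambda\,\cdot-k)$ whose support meets $Q$ is supported in $\Omega$. On a good tile $(w,Z)=(f,F)(\lambda x_1)$, and so $U+Z-w\otimes w=\mu\Id$. For each of the other tiles, $Q\cap\Omega$ is empty or a $(C/\lambda,C)$-cell.

Suppose that $(x,t)$ lies in one of these cells. Then a point within distance $C/\lambda$ of $(x,t)$ violates one of the inequalities that define $\Omega$. The speeds are bounded, so $x$ is within $C/\lambda$ of the boundary of the slice $\Omega_t$. The boundary of a convex set of diameter at most $1$ is covered by $C\lambda^{d-1}$ balls of radius $1/\lambda$. This gives the stated count.
\end{proof}

\subsection{Constant states}

\begin{prop}\label{p:const}
Every $(r,a)$-cell has a correction such that, for all $t$,
\[
\|w(t)\|_{L^q}^q\lesssim a^qr^d,\qquad[w(t)]_{\sigma,q}^q\lesssim a^qr^{d-\sigma q},\qquad\|Z(t)\|_{L^1}\lesssim a^2r^d .
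\]
\end{prop}
\begin{proof}
Assume that $r=a=1$, and call the given cell generation $0$. Apply Lemma \ref{l:lam} with $\lambda=n$ to each cell of generation $n-1$. This produces generation $n$; let $(w_n,Z_n)$ be the sum of the increments. Generation $n$ consists of $(C^n/n!,C^n)$-cells, and at most $C^n(n!)^{d-1}$ of them meet any time slice. So, with a larger $C$, they fill a volume of at most $C^n/n!$ in each slice, and
\[
\|w_n\|_{L^\infty}\le C^n,\qquad\|w_n(t)\|_{L^1}+\|Z_n(t)\|_{L^1}\le\frac{C^n}{n!},\qquad|Dw_n(t)|\le C^n .
\]
By \eqref{e:interp}, $w_n\in C^0(\R;\W)$, and $\|w_n(t)\|_{W^{\sigma,q}}^q\lesssim C^{nq}(n!)^{\sigma q-1}$. Hence $w=\sum w_n$ and $Z=\sum Z_n$ converge in the required spaces, uniformly in time. Almost every point of $\Omega$ lies in only finitely many generations. At such a point the state becomes Eulerian and is not changed afterwards.
\end{proof}

\subsection{Smooth states}

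\begin{prop}\label{p:smooth}
Let $(v,U)$ solve \eqref{e:lin} on $[-2,2]^{d+1}$, with $C^4$ norm at most $K$. Let $\Omega\subset(-1,1)^{d+1}$ be open, and suppose that $\del\Omega$ is covered by at most $K$ graphs $\{x_k=b(t)\}$ of $K$-Lipschitz functions. Then $(v,U)$ has a correction in $\Omega$ with $\|w(t)\|_{W^{\sigma,q}}\lesssim_K1$ for all $t$.
\end{prop}
\begin{proof}
Constants may depend on $K$. By Lemma \ref{l:pot} and a cutoff, $(v,U)=\mathcal B\Psi$ in $\Omega$, where $\Psi\in C^2_c(\R^{d+1})$ and $\|\Psi\|_{C^2}\lesssim1$. Expand $\Psi=\sum_{j,k}c_{j,k}M_{j,k}$ as in Lemma \ref{l:spline}(c). We delete the terms that are supported in $\Omega$, by adding
\[
\Phi=\lim_{J\to\infty}\Phi_J,\qquad\Phi_J=-\sum_{j\le J}\ \sum_{k:\,\supp M_{j,k}\subset\Omega}c_{j,k}M_{j,k} .
\]
The limit is uniform, since $|c_{j,k}|\lesssim4^{-j}$.

A tile of level $j$ is a tile scaled by $2^{-j}$; tiles of different levels are nested or disjoint. Fix $L\ge1$ larger than the diameter of $\supp M$. Call a tile $Q$ of level $j$ \emph{deep} if $\dist(Q,\Omega^c)>L2^{-j}$. No tile of level $0$ is deep. The maximal deep tiles partition $\Omega$, up to a set whose time slices are all null. A maximal deep tile of level $j$ is within $C2^{-j}$ of $\del\Omega$, because its parent is not deep. By the assumption on $\del\Omega$,
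\begin{equation}\label{e:count}
\text{at most $C2^{j(d-1)}$ maximal deep tiles of level $j$ meet any time slice.}
\end{equation}

Let $Q$ be such a tile. Every $M_{i,k}$ with $i\ge j$ whose support meets $Q$ is supported in $\Omega$. So on $Q$, for $J\ge j$,
\[
\Phi_J=-S_J\Psi+\sum_{i<j}\ \sum_{k:\,\supp M_{i,k}\not\subset\Omega}c_{i,k}M_{i,k} .
\]
Thus $|D^2\Phi_J|\lesssim j$ on $Q$, and this bound is clear for $J<j$. By \eqref{e:count}, $D^2\Phi_J$ is bounded in $L^2$. Hence $\mathcal B\Phi$ is an $L^2$ solution of \eqref{e:lin} that vanishes outside $\Omega$. Moreover, $(v,U)+\mathcal B\Phi$ equals a constant $(v_Q,U_Q)$ of size $O(j)$ on $Q$. This makes $Q$ a $(C2^{-j},Cj)$-cell. Let $(w_Q,Z_Q)$ be its correction from Proposition \ref{p:const}, and set
\[
(w,Z)=\mathcal B\Phi+\sum_Q(w_Q,Z_Q),\qquad\text{so that}\qquad w=\sum_Q\big((v_Q-v)\mathbf 1_Q+w_Q\big).
\]
By \eqref{e:interp} and Proposition \ref{p:const}, each summand of level $j$ in $w$ lies in $C^0(\R;\W)$, and the $q$th power of its $W^{\sigma,q}$ norm is $\lesssim j^q2^{-j(d-\sigma q)}$. By \eqref{e:disjoint} and \eqref{e:count}, level $j$ contributes at most $Cj2^{-j(1/q-\sigma)}$ to $\|w(t)\|_{W^{\sigma,q}}$. It contributes at most $Cj^22^{-j}$ to $\|Z(t)\|_{L^1}$. Both bounds are summable.
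\end{proof}

\begin{proof}[Proof of Proposition \ref{p:real}]
Let $\Omega_i=O_i\setminus\bigcup_{j<i}\overline{O_j}$. These open sets are disjoint and cover $\{R\ne0\}$ up to a null set. Pass to the rescaled variables of $O_i$. By (ii), the boundary of $\Omega_i$ lies in boundedly many graphs with Lipschitz constant at most $2K$.

The pair $(\hat v,\hat R)$ solves \eqref{e:ER} locally with some pressure $\hat P$, because the acceleration $\ddot z_i$ contributes only a gradient. Normalise $\hat P(0,\varsigma)=0$. Then (i) and the equation give $\|\hat P\|_{C^4}\lesssim_K1$. Apply Proposition \ref{p:smooth} to $(\hat v,\hat v\otimes\hat v+\hat P\Id-\hat R)$. Undoing the scaling and using \eqref{e:gal}, we obtain a correction $(w_i,Z_i)$ of $(v,U)$ in $\Omega_i$, where $U=v\otimes v+P\Id-R$.

The pair $(v+\sum w_i,U+\sum Z_i)$ solves \eqref{e:lin} and is Eulerian almost everywhere. So $v+\sum w_i$ is a weak solution. The bounds \eqref{e:real} follow by scaling and \eqref{e:disjoint}.
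\end{proof}

\section{Attaining the initial datum}\label{s:data}

We now prove Proposition \ref{p:data}. Until Subsection \ref{ss:L2}, we assume that $0<s<1/2$ and keep the notation of Section \ref{s:prep}.

\subsection{Removing the small scales}

The next proposition lowers the norm of a field from $AG$ to $C_0G$, where $C_0$ does not depend on $A$.

\begin{prop}\label{p:step}
There are $c,C_0>0$, depending only on $d$ and $s$, such that the following holds for $A\ge1$ and $0<\delta\le cA^{-2}$. Let $v_0\in\X_\ell$ be divergence-free, with
\[
\langle v_0\rangle_\ell\le C_1G,\qquad\|v_0\|_\ell\le AG .
\]
Then on $[0,\delta/G]$ there are a subsolution $(\bar v,R)$ with $\bar v(0)=v_0$, and a field $w\in C^0_t\W$ that vanishes near both endpoints, such that $\bar v+w$ is a weak solution and:
\begin{enumerate}
\item[(a)] $\|\bar v(\delta/G)\|_{\tilde\ell}\le C_0G$ for a scale function $\tilde\ell$ equimeasurable with $\ell/2$;
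\item[(b)] $\|\nabla\bar v\|_{L^\infty}\lesssim AG$, and for every Lipschitz field $V$ on $\T^d$,
\[
\int_0^{\delta/G}\|\div R\|_{L^p}\dd t\lesssim\|v_0-V\|_{L^p}+\|\nabla V\|_{L^\infty}\|\ell\|_{L^p};
\]
\item[(c)] $\|w(t)\|_{W^{\sigma,q}}^q\lesssim_\delta G^q\int\ell^{q-\sigma q}\dd x$. In particular, $\|w(t)\|_{H^s}^2\lesssim_\delta G^{2s}\|G\ell\|_{L^p}^p$.
\end{enumerate}
\end{prop}
\begin{proof}
Rescale time so that $G=1$. Let $\theta$ be smooth and non-decreasing, with $\theta=0$ on $[0,3\delta/8]$ and $\theta=1$ on $[5\delta/8,\delta]$. We solve \eqref{e:lag} with
\[
g=-\theta'(t)\,(v_0-\Tr_Yv_0).
\]
By Lemma \ref{l:trunc}, the bracket is a holomorphic function of $Y$ with values in $\X_\ell$ and norm $O(A)$. Since $\int\theta'=1$, a continuity argument shows that for small $c$ the solution exists on $[0,\delta]$, with $\|\dot Y\|_\ell\lesssim A$ and $\|Y\|_\ell\lesssim A\delta$. Integrate \eqref{e:lag}, and use Cauchy's estimates to replace $\mathcal G(Y)$ and $\Tr_Y$ by their values at $Y=0$. This gives
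\[
\dot Y(\delta)=v_0-\PP(v_0-\Tr_0v_0)+O(A^2\delta)=\PP\Tr_0v_0+O(A^2\delta)\qquad\text{in }\X_\ell .
\]
By Lemma \ref{l:trunc}, $\|\dot Y(\delta)\|_\ell\lesssim1$. Put $\bar v=\dot X\circ X^{-1}$. Then (a) follows from Lemma \ref{l:scale}(d).

The force is $f=g\circ X^{-1}$, and $\|f\|_{L^p}=\theta'\|v_0-\Tr_Yv_0\|_{L^p}$. Write $v_0=(v_0-V)+V$, and use the $L^p$ bound of Lemma \ref{l:trunc} on the first term and \eqref{e:trunc} on the second. This gives (b), once we have found $R$ with $\div R=f$.

To construct $R$, write
\[
f=\sum_if_i,\qquad f_i=-\theta'\,\big(\chi_i(v_0-\pi_i)\big)\circ X^{-1},\qquad z_i(t)=X(x_i,t).
\]
The field $f_i$ is supported in $B(z_i,\frac52\kappa\ell_i)$. Since $X$ preserves volume, \eqref{e:moments} says that $f_i(\cdot,t)$ is orthogonal to all affine functions.

Differentiating \eqref{e:lag} gives $\|\del_t^nY\|_\ell\lesssim_{n,\delta}1$. So the maps $(y,t)\mapsto\ell_i^{-1}(X(x_i+\ell_iy,t)-z_i(t))$ on $B(0,1/2)\times[0,\delta]$, their time derivatives, and their inverses in $y$ are bounded in $C^6$ in terms of $\delta$. The same then holds on $B(0,1/4)\times[0,\delta]$ for
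\[
\ell_i^{-1}\big(\bar v(z_i+\ell_iy,t)-\dot z_i\big)\qquad\text{and}\qquad\ell_i^{-1}f_i(z_i+\ell_iy,t).
\]
By Lemma \ref{l:invdiv}, $f_i=\div R_i$, where $R_i$ is symmetric, is supported in $B(z_i,3\kappa\ell_i)$, and vanishes when $\theta'=0$. Also $\ell_i^{-2}R_i(z_i+\ell_iy,t)$ is bounded in $C^5$ in terms of $\delta$. Set $R=\sum R_i$.

Let $O_i$ be the diamond with axis $z_i$, radius $8\kappa\ell_i$, centre time $\delta/2$ and half-height $\delta/4$. It contains $\supp R_i$. If $O_j$ meets the set $\{|x-z_i(t)|_\infty\le16\kappa\ell_i\}$, then applying $X^{-1}$ shows that $B(x_j,\ell_j/2)$ meets $B(x_i,\ell_i/2)$. There are boundedly many such $j$. For these, $\ell_j\sim\ell_i$ and $|\del_t^n(z_j-z_i)|\lesssim_{n,\delta}\ell_i$. So Proposition \ref{p:real} applies with $K=K(\delta)$ and $a_i\sim\ell_i/\delta$. It produces $w$, and (c) follows from \eqref{e:real} and \eqref{e:whitney}.
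\end{proof}

\subsection{Approximation of the datum}

Let $\Lambda\ge2$, to be chosen below, and put $G_k=\Lambda^k$. We may enlarge $C_0\ge1$ and reduce $c$ by amounts that depend only on $d$ and $s$.

\begin{lem}\label{l:comp}
For all large $k$ there are $C^6$ solutions $V_k$ of the Euler equations on $[0,c/G_k]$, scale functions $m_k(t)\ge G_k^{-2}$, and numbers $\varepsilon_k$, such that
\[
\|V_k(t)\|_{m_k(t)}\le C_0G_k,\qquad G_k\|m_k(t)\|_{L^p}+\|V_k(0)-\vin\|_{L^p}\le\varepsilon_k,\qquad\sum_kG_k^{2s}\varepsilon_k^p<\infty .
\]
\end{lem}
\begin{proof}
Let $o(x,r)=\inf_c(\fint_{B(x,r)}|\vin-c|^2)^{1/2}$, and define
\[
\rho_k(x)=2G_k^{-2}+\sup_{r>0}\,r\min\Big(1,\frac{o(x,r)}{G_kr}\Big)^2 .
\]
Then $o(x,r)\le G_k\sqrt{r\rho_k(x)}$ for $r\ge\rho_k(x)$. With $g_i(x)=2^io(x,2^{-i})$, we have
\[
\rho_k\lesssim(1+\|\vin\|_{L^2}^2)G_k^{-2}+\sup_{i\ge0}2^{-i}\min(1,g_i/G_k)^2 .
\]
Since $p>1$, we have $\sum_kG_k^{2-2p}<\infty$ and $\sum_kG_k^2\min(1,g/G_k)^{2p}\lesssim g^2$. Furthermore,
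\[
\sum_i2^{-ip}\|g_i\|_{L^2}^2\le\sum_i2^{2is}\fint_{|h|<2^{-i}}\|\vin(\cdot+h)-\vin\|_{L^2}^2\dd h\lesssim[\vin]_{s,2}^2 .
\]
Therefore $\sum_kG_k^2\|\rho_k\|_{L^p}^p<\infty$.

Put $\ell=(\rho_k)_*$. A non-negative $1$-Lipschitz function with small $L^p$ norm is at most $1$, so $\ell$ is a scale function for large $k$. By Lemma \ref{l:scale}(b), $o(x,r)\lesssim G_k\sqrt{r\ell(x)}$ for $r\ge\ell(x)$. By Lemmas \ref{l:trunc} and \ref{l:minor}, the field $V_k(0)=\PP\Tr_0\vin$ satisfies $\|V_k(0)\|_\ell\lesssim G_k$ and $\|V_k(0)-\vin\|_{L^p}\lesssim G_k\|\ell\|_{L^p}$. Now apply Corollary \ref{c:exact}, and take $\varepsilon_k=CG_k\|\rho_k\|_{L^p}$.
\end{proof}

\subsection{The iteration}

Let $\delta\le c/2$ be small, and put $t_k=\sum_{j\ge k}\delta/G_j\le c/G_k$. Lemma \ref{l:stab} gives
\begin{equation}\label{e:VV}
\|V_{k+1}(t)-V_k(t)\|_{L^p}\lesssim\varepsilon_k+\varepsilon_{k+1}\qquad(0\le t\le t_{k+1}).
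\end{equation}
The parameters are chosen in the following order. First comes a constant $C_*\ge1$ that depends only on $d$ and $s$, and is defined in \eqref{e:rec}. Then we fix $\Lambda$ with $C_*\Lambda^{-2s/p}\le1/2$. Then $\delta$ is taken small in terms of $\Lambda$, and finally $k_0$ is taken large. Put
\[
\omega_k=4C_*\sup_{j\ge k}G_j^{2s/p}\varepsilon_j,\qquad\text{so that }\omega_k\to0 .
\]

Fix $N>k_0$. We construct a weak solution $v^N$ on $[t_N,t_{k_0}]$, going forward in time, so that $k$ decreases from $N$ to $k_0$. The inductive assumption is that $v_k=v^N(t_k)$ satisfies, for some scale function $\ell_k\ge G_k^{-2}$,
\begin{equation}\label{e:ind}
\|v_k\|_{\ell_k}\le C_0G_k,\qquad E_k:=G_k\|\ell_k\|_{L^p}+\|v_k-V_k(t_k)\|_{L^p}\le G_k^{-2s/p}\omega_k .
\end{equation}
We start with $v_N=V_N(t_N)$ and $\ell_N=m_N(t_N)$.

\emph{The inductive step.} Assume \eqref{e:ind} for $k+1$. Write $V=V_k(t_{k+1})$, $D=v_{k+1}-V$ and $E=E_{k+1}+\varepsilon_k+\varepsilon_{k+1}$. By \eqref{e:VV}, $\|D\|_{L^p}\lesssim E$. With $\mathcal M$ the Hardy--Littlewood maximal function, put
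\[
\rho'=4C_0^2\,m_k(t_{k+1})+2G_k^{-1}\mathcal M(|D|^{p_0})^{1/p_0},\qquad\rho''=2C_0^2\Lambda^2\ell_{k+1}.
\]
By Lemma \ref{l:scale}(a), $\langle V\rangle_{\rho'}\le G_k/2$ and $\langle v_{k+1}\rangle_{\rho''}\le G_k$. Also $\langle D\rangle_{\rho'}\le G_k/2$, directly from the definition. So
\[
\ell=\big(\max(\ell_{k+1},\min(\rho',\rho''))\big)_*
\]
satisfies $\langle v_{k+1}\rangle_\ell\le C_1G_k$, by Lemma \ref{l:scale}(a) and (b). Furthermore,
\[
\max(\ell_{k+1},2G_k^{-2})\le\ell\le\min(\rho'',\ell_{k+1}+\rho').
\]
Since $p_0<p$, the maximal inequality gives $G_k\|\ell\|_{L^p}\lesssim E$. In particular $\ell\le1$ if $k_0$ is large, independently of $N$. By Lemma \ref{l:scale}(c), $\|v_{k+1}\|_\ell\le AG_k$ with $A=A(\Lambda)$.

We require $\delta\le cA^{-2}$, and apply Proposition \ref{p:step} on $[t_{k+1},t_k]$ with $G=G_k$. Set $v^N=\bar v+w$ on this interval, and $\ell_k=\tilde\ell\ge G_k^{-2}$. The first bound in \eqref{e:ind} is part (a) of that proposition. As $A\delta\le1$, part (b) and Lemma \ref{l:stab} give
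\begin{equation}\label{e:rec}
G_k\|\ell\|_{L^p}+\sup_{[t_{k+1},t_k]}\|\bar v-V_k\|_{L^p}\le C_*E ,
\end{equation}
where $C_*$ does not depend on $\Lambda$ or $\delta$. Finally,
\begin{equation}\label{e:close}
G_k^{2s/p}C_*E\le C_*\Lambda^{-2s/p}\omega_{k+1}+\tfrac12\omega_k\le\omega_k .
\end{equation}
This proves \eqref{e:ind} for $k$.

\emph{The $H^s$ estimate.} Constants may now depend on $\Lambda$ and $\delta$, but not on $N$. Let $k_0\le j\le k<N$ and $t\in[t_{k+1},t_k]$. Then
\[
v^N-V_j=w+(\bar v-V_k)+\sum_{j\le i<k}(V_{i+1}-V_i).
\]
We estimate $w$ by Proposition \ref{p:step}(c). The other terms have mean zero, and Lipschitz constants $O(G_k)$ and $O(G_i)$ respectively, so Lemma \ref{l:sum} applies to them. Using \eqref{e:VV}, \eqref{e:rec} and \eqref{e:close}, we obtain
\begin{equation}\label{e:Hs}
\sup_{t_N\le t\le t_j}\|v^N(t)-V_j(t)\|_{H^s}^2\lesssim\sum_{i\ge j}G_i^{2s}\varepsilon_i^p .
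\end{equation}
The same lemma bounds $\|\vin-V_j(0)\|_{H^s}^2$ by the same sum.

\emph{The limit.} By Proposition \ref{p:step}, the $v^N$ are bounded in $L^\infty(t_k,t_{k_0};W^{\sigma,q})$ for each $k$ and each $(\sigma,q)$. The equation bounds their time derivatives in a negative Sobolev space. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^0([t_k,t_{k_0}];\W)$ for every $k$. The limit $v$ is a weak solution on $(0,t_{k_0}]$, and it satisfies \eqref{e:Hs} on $(0,t_j]$. Since $V_j$ is continuous in $H^s$,
\[
\limsup_{t\to0}\|v(t)-\vin\|_{H^s}^2\lesssim\sum_{i\ge j}G_i^{2s}\varepsilon_i^p\qquad\text{for every }j\ge k_0 .
\]
So $v(t)\to\vin$ in $H^s$.

\emph{Coming to rest.} Take $k_0$ so large that $t_{k_0}<T$. By \eqref{e:ind} and $\ell_{k_0}\ge G_{k_0}^{-2}$, we have $v(t_{k_0})\in C^{6,1/2}$. Let $u$ be the classical solution that starts from it. Let $\zeta(t)$ pass smoothly from $1$ to $0$ after time $t_{k_0}$, within the lifespan of $u$ and before time $T$. Then $\zeta u$ is a subsolution with stress
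\begin{equation}\label{e:cutoff}
\zeta'\big(\nabla\Delta^{-1}u+(\nabla\Delta^{-1}u)^\TT\big)+(\zeta^2-\zeta)\,u\otimes u .
\end{equation}
Corollary \ref{c:real} completes the proof of Proposition \ref{p:data} for $s>0$. \hfill\qedsymbol

\subsection{The case $s=0$}\label{ss:L2}

Let $J_t=\exp(t^2\Delta)$, and consider
\[
\del_tu+\PP J_t\div(J_tu\otimes J_tu)=0 .
\]
For $t\ge\epsilon>0$ this is an ordinary differential equation in $L^2$ that conserves the norm. Solve it with $u(\epsilon)=\vin$. The time derivatives are uniformly bounded in a negative Sobolev space, and $J_t$ is compact for $t>0$. So we may let $\epsilon\to0$ along a subsequence. The limit is a weakly continuous solution with $u(0)=\vin$ and $\|u(t)\|_{L^2}\le\|\vin\|_{L^2}$. Hence $u(t)\to\vin$ strongly in $L^2$ as $t\to0$.

The field $\bar v=J_tu$ also tends to $\vin$ in $L^2$. For $t>0$ it is a smooth subsolution with stress
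\[
R=2t(\nabla\bar v+\nabla\bar v^\TT)+(1-J_t^2)(\bar v\otimes\bar v).
\]
We have $\|R(t)\|_{L^1}\to0$, because the uniformly bounded operators $t\nabla J_t$ on $L^2$ and $1-J_t^2$ on $L^1$ tend to zero strongly. After a cutoff in time as in \eqref{e:cutoff}, we may assume that $\bar v$ and $R$ vanish for $t\ge T/2$.

Put $\alpha=(|R|^2+t^2)^{1/4}$. Let $\tau:(0,T]\to(0,\infty)$ be $\frac1{100}$-Lipschitz with $\tau(t)\le t/100$. Set $t_1=T/2$ and $t_{n+1}=t_n-\tau(t_n)/2$, so that $t_n\to0$. For each $n$, take the points $x_i$ of Subsection \ref{ss:trunc} for $\ell=\tau(t_n)\alpha(\cdot,t_n)$. To each point we attach the diamond with centre time $t_n$, half-height $\tau(t_n)$ and radius $8\kappa\ell_i$, whose axis is the trajectory of $\bar v$ through $(x_i,t_n)$. Its amplitude is $8\kappa\alpha(x_i,t_n)$.

All the fields are smooth for $t>0$, and $\alpha$ is positive there. So we can choose $\tau$ so small that, for every $n$:
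\begin{itemize}
\item $\ell$ is a scale function, and $\tau(t_n)\|\nabla\bar v(t)\|_{L^\infty}\le1/100$ for $|t-t_n|\le10\tau(t_n)$;
\item $\alpha$ varies by a factor of at most $2$ on each diamond;
\item the rescaled fields $\hat v$ and $\hat R-\hat R(0,0)$ have $C^5$ norm at most $1$.
\end{itemize}
Also $|\hat R(0,0)|\le(8\kappa)^{-2}$. The $n$th layer of diamonds covers all times with $|t-t_n|\le\tau(t_n)/2$. A diamond meets only diamonds of comparable radius and amplitude, from boundedly many layers, and hence boundedly many in all. For two such diamonds, $|\dot z_i-\dot z_j|\le\|\nabla\bar v\|_{L^\infty}|z_i-z_j|\lesssim a_i$.

So Proposition \ref{p:real} applies with $K=K(d)$. By \eqref{e:real} and \eqref{e:whitney},
\[
\|w(t)\|_{L^2}^2\lesssim\sum_{n:\,|t-t_n|<\tau(t_n)}\|\alpha(t_n)\|_{L^2}^2\longrightarrow0\qquad\text{as }t\to0 .
\]
Thus $\bar v+w$ is the required solution. \hfill\qedsymbol

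\section{Energy iteration}\label{s:energy}

We prove Proposition \ref{p:energy} by switching thin shear layers on and off.

\emph{The switches.} Take $H\in C^\infty_c((0,1))$ with $\int|H'|^2=1$, and let $\bar u=H'(x_1)\ee_2$. For any smooth $\zeta(t)$, the field $\zeta\bar u$ is a subsolution with zero pressure and stress $\zeta'H(\ee_1\otimes\ee_2+\ee_2\otimes\ee_1)$. Corollary \ref{c:real} gives weak solutions $u^\pm\in C^0(\R;\W)$ whose velocity and pressure are supported in $\{0<x_1<1\}$. Here $u^+=0$ for $t\le0$ and $u^+=\bar u$ for $t\ge1$, while $u^-$ passes from $\bar u$ to $0$ in the same way.

Their energies $E^\pm$ are bounded by some integer $B$, and are H\"older continuous of every exponent $\gamma<1$. Indeed, let $u_\eta$ be the mollification of $u=u^\pm$ at scale $\eta$. The commutator estimate of \cite{CET94} gives, for $\sigma<1/3$ and $\sigma'<1/2$,
\[
\Big|\frac{\dd}{\dd t}\|u_\eta\|_{L^2}^2\Big|\lesssim\eta^{3\sigma-1}\|u\|_{W^{\sigma,3}}^3,\qquad\big|\|u\|_{L^2}^2-\|u_\eta\|_{L^2}^2\big|\lesssim\eta^{2\sigma'}\|u\|_{H^{\sigma'}}^2 .
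\]
To compare the times $t$ and $t'$, take $\eta=|t-t'|$.

For $N\in\mathbb N$ and $a>0$, restrict $au^\pm(Nx,aNt)$ to a single slab of width $1/N$. This is a weak solution on $\T^d$. It switches on or off a layer of energy $\epsilon=a^2/N$, in time $\tau=1/(aN)$. The $q$th power of its $W^{\sigma,q}$ norm is $\lesssim a^qN^{\sigma q-1}$. Note that $a^3=\epsilon/\tau$.

\emph{Reduction.} It suffices to treat a compactly supported Lipschitz function $e\not\equiv0$, with a solution supported in a given half of $\T^d$. In general, split $e$ by a partition of unity subordinate to the intervals $(m-1,m+1)$, $m\in\Z$, and use one half of the torus for even $m$ and the other for odd $m$.

\emph{The iteration.} Constants may depend on $e$. Let $e_1=e$ and $\epsilon_n=\|e\|_{L^\infty}/n!$. Suppose that $e_n$ is compactly supported, is H\"older continuous of every exponent $\gamma<1$, and satisfies $0\le e_n\le(B+3)\epsilon_n$. Stage $n$ uses layers of energy $\epsilon=\epsilon_{n+1}$, so that $\tau=\epsilon^{-1/2}N^{-3/2}$. Let $L\ge\epsilon_1$ be a large constant. Take $N=N_n$ to be the least integer $N\ge L/\epsilon$ such that $e_n$ oscillates by at most $\epsilon$ on every interval of length $\tau$. Put
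\[
\nu_k=\max\big(0,\lfloor e_n(k\tau)/\epsilon\rfloor-B-1\big),\qquad k\in\Z .
\]
Then $|\nu_{k+1}-\nu_k|\le1$. Let $u_n$ be the solution that has the first $\nu_k$ of its slabs switched on at time $k\tau$, and operates at most one switch during $[k\tau,(k+1)\tau]$. It needs at most $(B+3)(n+1)$ slabs, of width at most $\epsilon_{n+1}/L$. For large $L$, the slabs of all stages fit disjointly into half of $\T^d$.

Set $e_{n+1}=e_n-\|u_n\|_{L^2}^2$. On $[k\tau,(k+1)\tau]$, the energy of $u_n$ lies between $\epsilon\min(\nu_k,\nu_{k+1})$ and $\epsilon(\max(\nu_k,\nu_{k+1})+B)$, and it vanishes if $\nu_k=\nu_{k+1}=0$. Hence $0\le e_{n+1}\le(B+3)\epsilon_{n+1}$. Treating time increments smaller and larger than $\tau$ separately, we find that the H\"older seminorms satisfy
\[
[e_{n+1}]_{C^\gamma}\le[e_n]_{C^\gamma}+C_\gamma\epsilon\tau^{-\gamma}.
\]
By the minimality of $N$, either $N\le2L/\epsilon$, in which case $\tau\gtrsim\epsilon$, or $[e_n]_{C^\gamma}(3\tau)^\gamma>\epsilon$. In both cases $\epsilon\tau^{-\gamma}\lesssim1+[e_n]_{C^\gamma}$. By induction, $\epsilon\tau^{-\gamma}\le C_\gamma^n$ for every $\gamma<1$.

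The amplitude at stage $n$ therefore satisfies $a_n^3=\epsilon/\tau\le C_\gamma^n(n!)^{1/\gamma-1}$, with a larger $C_\gamma$, while $N_n\gtrsim n!$. Taking $\gamma$ close to $1$, we see that
\[
\sup_t\|u_n(t)\|_{W^{\sigma,q}}\lesssim n\,a_nN_n^{\sigma-1/q}
\]
is summable. The $u_n$ have disjoint supports. So $v=\sum u_n\in C^0(\R;\W)$ is a weak solution, and its energy is $\sum_n(e_n-e_{n+1})=e$. \hfill\qedsymbol

\section{Loss of regularity}\label{s:neg}

We prove Theorem \ref{t:neg} using two known facts. First, if $v$ is an admissible weak solution and $U$ is a smooth solution, the relative energy inequality (see \cite{Wie18}) gives
\begin{equation}\label{e:ws}
\|v(t)-U(t)\|_{L^2}\le\|v(0)-U(0)\|_{L^2}\exp\int_0^t\|\nabla U\|_{L^\infty}\dd t' .
\end{equation}
Second, a weak solution on $\T^3$ has constant energy if it lies in $L^3_tB^\beta_{3,\infty}$ for some $\beta>1/3$ \cite{CET94}, or in $L^3_tH^{5/6}$ \cite{CCFS08}.

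Fix $f,g\in C^\infty_c((1,2))$ with $\int f=0$, $g\not\equiv0$, and $f(y)=y$ on $\supp g$. Let $N_k\ge2^{k^2}$ be integers with $N_{k+1}\ge2N_k$, and put $A_k=2^{-k}N_k^{1/2-s}$. For $x_2\in[0,1)$, define
\[
u_k=A_k\Big(f(N_kx_2),\ 0,\ g(N_kx_2)\sin\big(2\pi N_k(x_1-tA_kf(N_kx_2))\big)\Big).
\]
These are smooth solutions with zero pressure and disjoint supports. So $U_n=\sum_{k\le n}u_k$ is a smooth solution. We have $\|u_k(t)\|_{L^2}\sim2^{-k}N_k^{-s}$ and $\|u_k(0)\|_{H^s}\lesssim2^{-k}$. Thus $\vin=\sum_ku_k(0)$ belongs to $H^s$. Choose the $N_k$ inductively so that $N_{n+1}^{-s}\exp\int_0^1\|\nabla U_n\|_{L^\infty}\dd t\le1$. By \eqref{e:ws}, every admissible solution with datum $\vin$ satisfies $\|v(t)-U_n(t)\|_{L^2}\lesssim2^{-n}$ for $t\le1$. Hence $v=\sum_ku_k$ for such $t$.

Fix $0<t\le1$. The Fourier coefficient of $v_3$ in $x_1$ at frequency $N_k$ is
\[
\frac{A_k}{2\mathrm i}\,g(N_kx_2)\exp(-2\pi\mathrm i\,\xi_kx_2),\qquad\xi_k=tA_kN_k^2 .
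\]
Since $\xi_k/N_k=t2^{-k}N_k^{3/2-s}\to\infty$, for large $k$ at least half of its $L^2$ mass is at frequencies of size at least $\xi_k/2$. Therefore
\[
\|v(t)\|_{H^s}\gtrsim2^{-k}(\xi_k/N_k)^s\longrightarrow\infty\qquad\text{as }k\to\infty .
\]
This proves (a). A solution as in (c) conserves energy, so (c) follows from (a).

For (b), we may assume that $s<5/6$. Interpolation between $H^s$ and $L^q$ gives $v\in L^\infty_{\mathrm{loc}}((0,T];B^{\vartheta s}_{3,\infty})$, where $\frac13=\frac\vartheta2+\frac{1-\vartheta}q$. As $q\to\infty$, we have $\vartheta s\to2s/3>1/3$. So the energy is constant on $(0,T]$, and by continuity on $[0,T]$. This contradicts (a). \hfill\qedsymbol

\appendix

\section{Potentials and the inverse divergence}\label{a:pot}

We sum over repeated indices. For symmetric matrices $H$ and $H'$, let
\[
(H\boxtimes H')_{kilj}=H_{kl}H'_{ij}-H_{kj}H'_{il}-H_{il}H'_{kj}+H_{ij}H'_{kl}.
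\]
A \emph{potential} is a pair $\Psi=(\phi,\Theta)$, where $\phi$ is an antisymmetric matrix field and $\Theta_{kilj}=-\Theta_{iklj}=\Theta_{ljki}$. With $b=\div\phi$, define
\[
\mathcal B\Psi=\Big(\del_1b,\ -\del_t(\ee_1\otimes b+b\otimes\ee_1)+(\del_i\del_j\Theta_{kilj})_{k,l}\Big).
\]

\begin{lem}\label{l:pot}
$\mathcal B\Psi$ solves \eqref{e:lin}. Conversely, every $C^4$ solution of \eqref{e:lin} on $[-2,2]^{d+1}$ equals $\mathcal B\Psi$ for a potential with $\|\Psi\|_{C^2}\lesssim\|(v,U)\|_{C^4}$.
\end{lem}
\begin{proof}
The first claim holds because $\div b=0$, and because $\Theta$ is antisymmetric in its last two indices. For the converse, suppress $t$ and define $\phi$ by $\phi|_{x_1=0}=0$ and
\[
\del_1\phi(x)=\int_0^1\vartheta^{d-2}\big(v(\vartheta x)\otimes x-x\otimes v(\vartheta x)\big)\dd\vartheta .
\]
Since $\div v=0$, we get $\del_1b=\int_0^1\del_\vartheta(\vartheta^{d-1}v(\vartheta x))\dd\vartheta=v$. Then $\Sigma=U+\del_t(\ee_1\otimes b+b\otimes\ee_1)$ is symmetric, divergence-free, and of class $C^2$. For such a field, and with $\mathsf E=x\cdot\nabla$, the product rule gives
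\[
\del_i\del_j\big(\Sigma\boxtimes(x\otimes x)\big)_{kilj}=\big((\mathsf E+d+1)(\mathsf E+d)-2(\mathsf E+d+1)+2\big)\Sigma_{kl}=(\mathsf E+d)(\mathsf E+d-1)\Sigma_{kl}.
\]
Put $\Theta(x)=\int_0^1\vartheta^{d-2}(1-\vartheta)\,\Sigma(\vartheta x)\boxtimes(x\otimes x)\dd\vartheta$. Then $\del_i\del_j\Theta_{kilj}=\int_0^1(1-\vartheta)\del_\vartheta^2(\vartheta^d\Sigma_{kl}(\vartheta x))\dd\vartheta=\Sigma_{kl}$.
\end{proof}

Compactly supported symmetric inverses of the divergence were introduced into convex integration in \cite{IO16}. The following version is enough for us.

\begin{lem}\label{l:invdiv}
Let $B$ be a ball, and let $f(x,t)$ be a $C^6$ vector field, compactly supported in $B$ and orthogonal to affine functions of $x$ at each time. Then $f=\div R$, where $R$ is symmetric and supported in $B$, depends linearly on $f$ at each time, and satisfies $\|R\|_{C^5}\lesssim_B\|f\|_{C^6}$.
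\end{lem}
\begin{proof}
Bogovski\u\i's operator $\mathcal A$ is linear, preserves compact support in $B$, and satisfies $\div\mathcal Ah=h$ when $\int h=0$. It maps $W_0^{m,r}(B)$ to $W_0^{m+1,r}(B)$ for $1<r<\infty$ \cite[Section III.3]{Gal11}, so it is bounded on compactly supported $C^m$ functions. Since $\int\mathcal Af_k=-\int xf_k=0$, we can apply it twice. This gives $f_k=\del_i\del_jH_{k,ij}$, where we may take $H$ symmetric in $i,j$. Set $R_{kl}=\del_j(H_{k,lj}+H_{l,kj}-H_{j,kl})$.
\end{proof}

\section{A box spline}

The general theory is in \cite{BHR93}; we prove what we need. In $\R^{d+1}$, with time direction $\ee_t$, let
\[
\eta_1=\ee_1+\ee_t,\quad\eta_i=\ee_i\ (2\le i\le d),\quad\eta_{d+1}=\ee_t,\quad\eta_{d+2}=\sum_{i\le d+1}\eta_i,\quad\eta_{d+3}=\sum_{i\le d+1}i\eta_i .
\]
The first $d+1$ vectors form a basis of $\Z^{d+1}$, and any $d+1$ of them are linearly independent. Let $\mu_i$ be the uniform probability measure on the segment $[0,1]\eta_i$, and put $M=\mu_1*\dots*\mu_{d+3}$. Then $M\ge0$ and $\sum_{k\in\Z^{d+1}}M(\cdot-k)=1$.

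Let $\mathcal H$ be the union of the integer translates of all hyperplanes spanned by $d$ of the $\eta_i$. The \emph{tiles} are the components of the complement of $\mathcal H$. They are bounded convex polytopes, and there are finitely many up to translation. Only $d-1$ of the $\eta_i$ have zero time component, so the facets have bounded speed. Since $\mathcal H\subset\frac12\mathcal H$, the dyadically scaled tiles are nested.

\begin{lem}\label{l:spline}
\begin{enumerate}
\item[(a)] Each second derivative of $M$ is a linear combination of functions $(\delta_0-\delta_{\eta_i})*(\delta_0-\delta_{\eta_j})*\mathbf 1_\Pi$, where $i\ne j$ and $\Pi$ is the parallelepiped spanned by the other $d+1$ vectors. In particular, it is constant on each tile.
\item[(b)] The function $\sum_kc(k_1)M(\cdot-k)$ depends only on $x_1$. Its second derivative on $n<x_1<n+1$ is $c(n)-2c(n-1)+c(n-2)$.
\item[(c)] Let $M_{j,k}=M(2^j\cdot-k)$ and $\bar y=\eta_{d+2}+\frac12\eta_{d+3}$. Let $\Psi\in C^2_c(\R^{d+1})$ with $\|\Psi\|_{C^2}\le1$, and put $S_J\Psi=\sum_k\Psi(2^{-J}(k+\bar y))M_{J,k}$. Then $S_J\Psi\to\Psi$ uniformly, $|D^2S_J\Psi|\lesssim1$, and
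\[
S_J\Psi=\sum_{j=0}^J\sum_kc_{j,k}M_{j,k},\qquad|c_{j,k}|\lesssim4^{-j},
\]
with coefficients that do not depend on $J$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $\eta_i\cdot\nabla\mu_i=\delta_0-\delta_{\eta_i}$. Write the first direction of differentiation as a combination of the $\eta_i$. In each resulting term, write the second direction as a combination of the remaining vectors.

(b) The sum equals $c(\lfloor x_1\rfloor)*\mu_{d+2}*\mu_{d+3}$, and both $\eta_{d+2}$ and $\eta_{d+3}$ have $x_1$-component $1$.

(c) The convergence follows from $\sum_kM_{J,k}=1$. The bound on $D^2S_J\Psi$ follows from (a) and summation by parts. Bisecting each segment gives $M(y)=\frac14\sum_{\epsilon\in\{0,1\}^{d+3}}M(2y-\sum\epsilon_i\eta_i)$. Hence $\sum_lc(l)M_{j-1,l}=\sum_kc'(k)M_{j,k}$, where $c'(k)$ is the average of $c$ over the four points
\[
l=\big\lfloor(k-\epsilon\eta_{d+2}-\epsilon'\eta_{d+3})/2\big\rfloor,\qquad\epsilon,\epsilon'\in\{0,1\}.
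\]
The integer parts are taken in the basis $\eta_1,\dots,\eta_{d+1}$. Since $\lfloor m/2\rfloor+\lfloor(m-1)/2\rfloor=m-1$, the average of the four points $l+\bar y$ is $(k+\bar y)/2$. By Taylor's formula, the coefficients of $S_j\Psi-S_{j-1}\Psi$ are $O(4^{-j})$.
\end{proof}

\section{Two $L^p$ estimates}

Here $0<s<1/2$ and $p=2-2s$. The first estimate is standard; compare \cite[Appendix C]{KM22}.

\begin{lem}\label{l:stab}
Let $u$ and $u'$ be $C^1$ solutions of the Euler equations with forces $f$ and $0$, and suppose that $|\nabla u|+|\nabla u'|\le G$. Then for $t\ge0$,
\[
\|(u-u')(t)\|_{L^p}\lesssim\exp(CGt)\Big(\|(u-u')(0)\|_{L^p}+\int_0^t\|f\|_{L^p}\dd t'\Big).
\]
\end{lem}
\begin{proof}
The difference $D=u-u'$ solves $\del_tD+u\cdot\nabla D+\nabla\pi=f-D\cdot\nabla u'$. Since $\div(u\cdot\nabla D)=\div(D\cdot\nabla u)$, the Calder\'on--Zygmund inequality gives $\|\nabla\pi\|_{L^p}\lesssim\|f\|_{L^p}+G\|D\|_{L^p}$. Integrate along the flow of $u$ and apply Gr\"onwall's inequality.
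\end{proof}

The second is a summed Gagliardo--Nirenberg inequality, similar to Oru's lemma in \cite{BM01}.

\begin{lem}\label{l:sum}
Let $G_j=\Lambda^j$ with $\Lambda\ge2$, and suppose that $\|\nabla D_j\|_{L^\infty}\le G_j$. Then
\[
\Big[\sum_jD_j\Big]_{s,2}^2\lesssim\sum_jG_j^{2s}\|D_j\|_{L^p}^p .
\]
\end{lem}
\begin{proof}
By Fatou's lemma, we may assume that the sum is finite. Let $r>0$, let $0\le x_j\le G_jr$, and put $S=\sum x_j$. The terms with $G_jr\le S/4$ contribute at most $S/2$. Applying H\"older's inequality with exponent $2-s$ to the others gives $S^2\lesssim\sum_jx_j^{2-s}(G_jr)^s$. Now
\[
|D_j(x+h)-D_j(x)|\le\min(G_j|h|,|D_j(x)|)+\min(G_j|h|,|D_j(x+h)|).
\]
The two terms contribute equally after integration in $x$. So the left-hand side of the lemma is at most a constant times
\[
\sum_j\int_{\T^d}\int_0^\infty\min(G_jr,|D_j(x)|)^{2-s}(G_jr)^s\,\frac{\dd r}{r^{1+2s}}\dd x=C\sum_jG_j^{2s}\int_{\T^d}|D_j|^{2-2s}\dd x .\qedhere
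\]
\end{proof}

\end{document}
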